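\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\def\dist{{\rm dist}}
\def\tM{\widetilde M}
\def\dd{\mathsf{d}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\title{A Margulis lemma for Ricci flows and the fundamental group of ancient solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a generalized Margulis lemma for Ricci flows, with constants depending only on the dimension. If a flow has existed for time $r^2$, then the loops of length at most $\varepsilon(n)r$ at a point generate a group with a nilpotent subgroup of index at most $C(n)$. It follows that the fundamental group of an ancient solution, collapsed or not, has a nilpotent subgroup of index at most $C(n)$. The results hold for all closed flows, and for all complete flows whose curvature is bounded on compact time intervals.
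\end{abstract}

\section{Introduction}

Kapovitch and Wilking \cite{KW11} proved that, on a complete $n$-manifold with $\Ric\ge-(n-1)$, the loops of length at most $\varepsilon(n)$ at a point generate a group which has a nilpotent subgroup of index at most $C(n)$. This generalized Margulis lemma goes back to a conjecture of Gromov and was known earlier under a lower sectional curvature bound \cite{FY92,KPT10}. It is the basic topological fact about collapsed manifolds.

Can the Ricci lower bound be replaced by the assumption that the metric has been evolving by Ricci flow for unit time? Bamler \cite{Bam20a,Bam20c} showed that such a replacement is possible for much of the theory of \emph{noncollapsed} manifolds. In particular, he proved that an ancient solution with bounded Nash entropy has finite fundamental group \cite{Bam21}; for shrinkers see \cite{Wy08}. When the entropy is unbounded the group can be infinite, and the structure theory of \cite{Bam20c} does not apply.

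In this article we answer the question affirmatively. Our starting point is the idea by which Chan, Ma and Zhang \cite{CMZ21} obtained a uniform Sobolev inequality on ancient solutions: two conjugate heat flows remain at bounded Wasserstein distance, so they cannot be told apart at large scales. We apply this on the universal cover, to a conjugate heat kernel and its images under deck transformations. We also keep track of the amount by which the distance decreases. This dissipation takes the place of an entropy bound.

All Ricci flows $(M^n,g_t)_{t\in I}$ below are connected and complete, and satisfy
\begin{equation}\label{curv}
\sup_{M\times I'}|{\Rm}|<\infty\quad\text{for every compact interval } I'\subset I.
\end{equation}
This is automatic if $M$ is closed. It serves only to justify computations, and no constant depends on it. Our main result is the following.

\begin{Theorem}\label{main}
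For every $n$ there are $\varepsilon(n)>0$ and $C(n)<\infty$ with the following property. Suppose that $[-r^2,0]\subset I$, and let $\Gamma\subset\pi_1(M,p)$ be a subgroup generated by loops of $g_0$-length at most $\varepsilon(n)r$. Then $\Gamma$ can be generated by $C(n)$ elements, and it has a nilpotent subgroup whose index and step are at most $C(n)$.
\end{Theorem}

Flows of small almost flat metrics on nilmanifolds show that ``nilpotent'' cannot be replaced by ``abelian''. Expanding hyperbolic manifolds show that $r$ is the correct length scale. On an ancient solution $r$ is arbitrary, and we obtain a counterpart of Bamler's theorem with no entropy assumption.

\begin{Theorem}\label{ancient}
Let $(M^n,g_t)_{t\le0}$ be an ancient Ricci flow satisfying \eqref{curv}. Then $\pi_1(M)$ has a nilpotent subgroup whose index and step are at most $C(n)$. Every finitely generated subgroup of $\pi_1(M)$ can be generated by $C(n)$ elements. In particular, this holds for all closed ancient flows and for all steady solitons of bounded curvature.
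\end{Theorem}

Two weaker statements are within reach of known results, and we do not claim them. First, Bamler's volume bound \cite[Theorem 8.1]{Bam20a} and the theorems of Milnor and Gromov \cite{Mi68,Gr81} show that the finitely generated subgroups in Theorem \ref{ancient} are virtually nilpotent, with no control of the index or of the number of generators. Second, a packing estimate such as \cite[Theorem 9.11]{Bam20a} and the theorem of Breuillard, Green and Tao \cite{BGT12} give Theorem \ref{main} modulo an unknown finite subgroup. Packing alone cannot control this subgroup, since all powers of the symmetric group $S_3$ carry invariant metrics with the same doubling constant. Most of our proof concerns this finite subgroup, and to our knowledge the theorems are new even when $\pi_1(M)$ is finite.

As a further application, we have the following constraints on the long-time behavior of arbitrary closed flows.

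\begin{Corollary}\label{longtime}
Let $(M^n,g_t)_{t\in[0,T)}$, $T\le\infty$, be a Ricci flow on a closed manifold, and let $0<t<T$.
\begin{enumerate}[(1)]
\item If $\diam(g_t)\le\frac13\varepsilon(n)\sqrt t$, then $\pi_1(M)$ has a nilpotent subgroup of index at most $C(n)$.
\item If $\diam(g_t)\le D\sqrt t$, then $\pi_1(M)$ can be generated by $C(n,D)$ elements.
\item If $M$ admits a metric of negative sectional curvature, then at some point every noncontractible loop has $g_t$-length at least $\varepsilon(n)\sqrt t$.
\end{enumerate}
\end{Corollary}

Kapovitch and Wilking also find a nilpotent basis of length at most $n$, whereas our bounds on the step and the number of generators are not explicit. We also leave open whether the fundamental group of a closed ancient flow is virtually abelian.

\section{Proof of Theorem 1.1}

After rescaling we may assume $r^2=2$. The maximum principle gives $R\ge-n/2$ on $M\times[-1,0]$, and all times below lie in $[-1,0]$. The letters $c,C$ denote positive constants depending only on $n$. Everything up to and including Lemma \ref{field} applies to any connected cover of $M$.

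We write $\Box=\partial_t-\Delta$, $d\nu_{y,t|s}=K(y,t\,|\,\cdot,s)\,dg_s$ and $P_{s,t}\phi(y)=\int\phi\,d\nu_{y,t|s}$. The total variation norm, which is the $L^1$ norm of the density, is denoted by $\|\cdot\|$. For a fixed base point $(y,t)$ put
\[
k=\log K(y,t\,|\,\cdot,\cdot),\qquad S=\Ric-\nabla^2k .
\]
Away from the base time, $K$ has two-sided Gaussian bounds \cite[Theorems 26.25, 26.31]{RFV3}. The gradient estimates of \cite{Zh06,EKNT08}, Shi's estimates and interior parabolic estimates then show that the derivatives of $\log K$, in all variables, grow at most polynomially in the distance. This justifies the differentiations and integrations by parts below.

We shall use the following known facts \cite{Per02,HN14,Bam20a}; see \cite{MZ21,Bam21} for the noncompact setting. With $H_n=\frac{(n-1)\pi^2}2+4$,
\begin{gather}
|\nabla P_{s,t}\phi|\le P_{s,t}|\nabla\phi|,\label{grad}\\
2(t-s)|\nabla P_{s,t}\phi|^2\le P_{s,t}\phi^2-(P_{s,t}\phi)^2\le2(t-s)P_{s,t}|\nabla\phi|^2,\label{poin}\\
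\iint\dist_s^2\,d\nu_{y,t|s}\,d\nu_{y,t|s}\le H_n(t-s),\label{var}\\
\int(|\nabla k|^2+R)\,d\nu_{y,t|s}\le\frac n{2(t-s)},\qquad
\frac d{ds}\int(|\nabla k|^2+R)\,d\nu_{y,t|s}=2\int|S|^2d\nu_{y,t|s}.\label{F}
\end{gather}
By \eqref{var}, the measure $\nu_{y,t|s}$ has a \emph{center}, that is, a point $z$ with $\int\dist_s^2(z,\cdot)\,d\nu_{y,t|s}\le H_n(t-s)$.

We record three consequences. First, for two conjugate heat flows $\mu,\mu'$, the $W_1$-distance does not increase backward in time by \eqref{grad}, and \eqref{poin} gives
\begin{equation}\label{TV}
\|\mu_s-\mu_s'\|\le(t-s)^{-1/2}\,\dist_{W_1}^{g_t}(\mu_t,\mu_t').
\end{equation}
Second,
\begin{equation}\label{int}
\int|\nabla k|^2d\nu_{y,t|s}\le\frac n{t-s},\qquad
\int_{-1}^{t-\tau}\!\!\int\big(|S|^2+|\nabla k|^4\big)\,d\nu_{y,t|s}\,ds\le\frac C\tau .
\end{equation}
The bounds on $|\nabla k|^2$ and $|S|^2$ follow from \eqref{F} and $R\ge-n/2$. Since $\Box R=2|{\Ric}|^2$, the same space-time bound holds for $|{\Ric}|^2$, and hence for $|\nabla^2k|^2$. Integration by parts gives $\int|\nabla k|^4d\nu\le(\sqrt n+2)\int|\nabla k|^2|\nabla^2k|\,d\nu$, which finishes the proof of \eqref{int}.

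Third, let $\mathsf I(y,t;s)=\int|\nabla_yK|^2K^{-1}dg_s$ be the trace of the Fisher metric. Then
\begin{equation}\label{fisher}
(t-s)\,\mathsf I(y,t;s)\ \text{ is at most }n/2\text{ and is nondecreasing in }s .
\end{equation}
The monotonicity is due to Chow and Koirala \cite{CK26}. The bound is dual to the first inequality in \eqref{poin}. For $u=\partial_eK/K$ with $e\in T_yM$, the second inequality gives $\frac d{ds}\int u^2d\nu=2\int|\nabla u|^2d\nu\ge(t-s)^{-1}\int u^2d\nu$, which is the monotonicity.

We measure displacement by the pseudometrics
\[
\dd_{t,\tau}(y,y')=\tfrac12\|\nu_{y,t|t-\tau}-\nu_{y',t|t-\tau}\|\le\min\Big\{1,\frac{\dist_t(y,y')}{2\sqrt\tau}\Big\},
\]
which are nonincreasing in $\tau$. Our first lemma is a quantitative form of the observation in \cite[Lemma 2.2]{CMZ21}.

\begin{Lemma}\label{merge}
There is $C_0=C_0(n)$ such that $\dd_{t,\delta}(y,y')\le\frac56$ implies
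\[
\dist_{W_1}^{g_{t-\delta}}(\nu_{y,t|t-\delta},\nu_{y',t|t-\delta})\le C_0\sqrt\delta,\qquad
\dd_{t,\tau}(y,y')\le C_0\sqrt{\delta/\tau}\quad\text{for }0<\tau\le t+1 .
\]
\end{Lemma}
\begin{proof}
The two measures have a common part of mass $\frac16$. Integrating the triangle inequality against it shows that their centers are at distance at most $2\sqrt{6H_n\delta}$. This gives the first estimate. The second follows from \eqref{TV} if $\tau\ge2\delta$, and is trivial otherwise.
\end{proof}

The next lemma is a variant of \cite[Theorem 9.11]{Bam20a}. We include a proof which covers the noncompact case.

\begin{Lemma}\label{pack}
Let $t-2\delta\ge-1$. Suppose that the measures $\nu_{y_j,t|t-\delta}$, $1\le j\le m$, have mutual $W_1$-distances at most $L\sqrt\delta$, and that $\dd_{t,\delta}(y_i,y_j)\ge\theta>0$ for $i\ne j$. Then $m\le C(n,L,\theta)$.
\end{Lemma}
\begin{proof}
Write $\Ent(\mu|\mu')=\int\log\frac{d\mu}{d\mu'}\,d\mu$. We need F.-Y. Wang's log-Harnack inequality in the form
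\begin{equation}\label{logH}
\Ent(\nu_{y,t|s}\,|\,\nu_{y',t|s})\le\frac{\dist_t^2(y,y')}{4(t-s)} .
\end{equation}
To see this, let $u$ be a heat solution bounded between positive constants, and let $\ell:[s,t]\to M$ be a minimal $g_t$-geodesic from $y$ to $y'$. By \eqref{grad},
\[
\tfrac d{dq}P_{q,t}(\log u_q)(\ell(q))\ge P_{q,t}\big(|\nabla\log u_q|^2-|\ell'||\nabla\log u_q|\big)\ge-\tfrac14|\ell'|^2 .
\]
Integrating and using the variational formula for $\Ent$ gives \eqref{logH}.

Now let $\nu^j_\tau=\nu_{y_j,t|t-\tau}$, let $\bar\nu_\tau$ be their average, and put $U(\tau)=\frac1m\sum_j\Ent(\nu^j_\tau|\bar\nu_\tau)$. For $\tau\le\delta/2$, the $\nu^j_\tau$ have mutual $W_1$-distances at least $\theta\sqrt\delta$ by \eqref{TV}. Hence, for $\tau_0=c\theta^2\delta$, the balls of radius $\sqrt{2H_n\tau_0}$ about their centers are disjoint. Each ball carries at least half of the corresponding measure, so Jensen's inequality gives $U(\tau_0)\ge\frac12\log m-\log2$. Identifying measures with densities, we have by \eqref{int}
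\[
-U'(\tau)=\frac1m\sum_j\int|\nabla\log\nu^j_\tau|^2d\nu^j_\tau-\int|\nabla\log\bar\nu_\tau|^2d\bar\nu_\tau\le\frac n\tau .
\]
Finally, the convexity of $\Ent$, together with \eqref{logH} on $[t-2\delta,t-\delta]$, gives
\[
U(2\delta)\le\max_{i,j}\frac1{4\delta}\iint\dist_{t-\delta}^2\,d\nu^i_\delta\,d\nu^j_\delta\le C(1+L^2).
\]
These three estimates bound $m$.
\end{proof}

We next consider two infinitesimally close base points, for which the Wasserstein contraction has a useful deficit. Related formulas appear in \cite{ACT08,MT10,GM14}.

\begin{Lemma}\label{field}
For every $(y,t)$ and every unit vector $e\in T_yM$ there are smooth vector fields $Y=Y_s$, $s<t$, with $|Y|\le1$, such that
\begin{gather}
\partial_eP_{s,t}\phi(y)=\int Y\phi\,d\nu_{y,t|s}\quad\text{for every bounded Lipschitz function }\phi,\label{Y1}\\
\partial_sY=-\Delta Y-2\nabla_{\nabla k}Y+\Ric(Y),\qquad
\int_{-1}^t\!\int|\nabla Y|^2d\nu_{y,t|s}\,ds\le\tfrac12.\label{Y2}
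\end{gather}
\end{Lemma}
\begin{proof}
Evolve bounded $1$-forms by $\partial_t\omega=\Delta\omega-\Ric(\omega)$. The differential of a heat solution satisfies this equation. Since $\Box|\omega|^2=-2|\nabla\omega|^2$, we have $|\omega_t(e)|\le\int|\omega_s|\,d\nu_{y,t|s}$. Thus $\omega_t(e)=\int\omega_s(Y_s)\,d\nu_{y,t|s}$ for a field with $|Y|\le1$, and \eqref{Y1} follows.

The field $Z=e^kY$ is a weak, hence smooth, solution of the adjoint equation $\partial_sZ=-\Delta Z+\Ric(Z)+RZ$. This is the equation in \eqref{Y2}. By interior estimates the derivatives of $Y$ grow at most polynomially, and the equation gives
\[
\frac d{ds}\int|Y|^2d\nu_{y,t|s}=2\int|\nabla Y|^2d\nu_{y,t|s}.
\]
It remains to integrate and use $|Y|\le1$.
\end{proof}

From now on we work on the universal cover $\tM$. Fix a lift $x$ of $p$, and put
\[
\nu_t=\nu_{x,0|t},\qquad \sigma=\frac1{1600H_n},\qquad J=[-3\sigma,-\sigma].
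\]
Let $F$ be a finite group of deck transformations and let $0<\delta\le\frac18$. Consider a seminorm $\|\cdot\|_*\le\|\cdot\|$ on integrable densities which is invariant under $F$ and under every diffeomorphism commuting with $F$. We call
\[
a(z,t)=\|\nu_{z,t|t-\delta}\|_*
\]
an \emph{intrinsic function at scale $\delta$}. It is $F$-invariant and locally Lipschitz, and $|\nabla a|\le\delta^{-1/2}$ by \eqref{TV}.

The next lemma gives derivative bounds which are independent of $\delta$. It plays the role of the ``zooming in'' diffeomorphisms of \cite{KW11}, and its proof is a commutator estimate in the spirit of \cite{AT14}. We write $|Ya|$ for the upper limit of the absolute difference quotients of $a$ along $Y$.

\begin{Lemma}\label{transport}
Fix $F$ and $\delta$ as above.
\begin{enumerate}[(1)]
\item Let $Y$ be the lift to $\tM$ of the field of Lemma \ref{field} on $\tM/F$, based at the image of $(y,t)$. There is a function $B$ such that $|Ya|\le B$ for all intrinsic functions $a$ at scale $\delta$, and
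\[
\int_{-1+\delta}^t\int B^2\,d\nu_{y,t|t_0}\,dt_0\le C .
\]
\item If $\kappa$ is an $L$-Lipschitz function of one or two intrinsic functions at scale $\delta$, then
\[
\Big|\int\kappa(\cdot,t)\,d\nu_t-\int\kappa(\cdot,t')\,d\nu_{t'}\Big|\le CL|t-t'|^{1/4}\quad\text{for }t,t'\in J.
\]
\end{enumerate}
\end{Lemma}
\begin{proof}
In this proof $k$ and $S$ are defined on $\tM/F$ and lifted to $\tM$. Their base point is the image of $(y,t)$ in (1), and of $(x,0)$ in (2).

(1) Fix $(z,t_0)$ with $t_0<t$. Put $s_0=t_0-\delta$, $\mu=\nu_{z,t_0|s_0}$ and $k_z=\log K(z,t_0\,|\,\cdot,\cdot)$, where this kernel is taken on $\tM$. For a compactly supported $F$-invariant field $X$, the invariance of the seminorm under the flow of $X$ gives
\begin{equation}\label{inv}
\|\mu-\theta\dv(X\mu)\|_*=\|\mu\|_*+o(\theta)\quad\text{as }\theta\to0 .
\end{equation}
This extends to $X=Y$ and $X=\nabla k$, because cutting off these fields far away changes $\dv(X\mu)$ arbitrarily little in $L^1$. Consequently
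\[
|Ya|(z,t_0)\le\|\partial_Y\mu+\dv(Y_{s_0}\mu)\|,
\]
where $\partial_Y$ acts on the base point $z$.

To estimate this norm, let $\phi\in C_c^\infty(\tM)$ with $|\phi|\le1$, and let $w=P_{s_0,s}\phi$. Then $|\nabla w|\le(s-s_0)^{-1/2}$. By \eqref{Y2},
\begin{equation}\label{commY}
\Box(Yw)=-2\,dw(\Delta Y+\nabla_{\nabla k}Y)-2\langle\nabla^2w,\nabla Y\rangle=-2e^{-k}\dv(e^k\Xi),
\end{equation}
where $\Xi^i=\nabla^iY^j\,\partial_jw$. Therefore the integral of $\phi$ against $\partial_Y\mu+\dv(Y_{s_0}\mu)$ equals
\[
Yw(z,t_0)-\int Y\phi\,d\mu=2\int_{s_0}^{t_0}\!\!\int\langle\Xi,\nabla k_z-\nabla k\rangle\,d\nu_{z,t_0|s}\,ds .
\]
The weight $\varpi(s)=((s-s_0)(t_0-s))^{-1/2}$ has integral $\pi$. Define
\[
\alpha^2=\int_{s_0}^{t_0}\varpi\,P_{s,t_0}|\nabla Y|^2\,ds,\qquad
\beta^4=\delta^2\int_{s_0}^{t_0}\varpi\,P_{s,t_0}|\nabla k|^4\,ds .
\]
H\"older's inequality and the first estimate of \eqref{int}, applied to $k_z$, yield $|Ya|\le C\alpha(1+\beta)$. We may therefore take $B=\min\{\delta^{-1/2},C\alpha(1+\beta)\}$. Separating the cases $\beta\le1$ and $\beta>1$, we get
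\[
B^2\le C\alpha^2+\delta^{-1}\beta^4 .
\]
By the reproduction formula, Fubini's theorem, \eqref{Y2} and \eqref{int},
\[
\int_{-1+\delta}^t\int\alpha^2\,d\nu_{y,t|t_0}\,dt_0\le\frac\pi2,\qquad
\int_{-1+\delta}^{t-\delta}\int\beta^4\,d\nu_{y,t|t_0}\,dt_0\le C\delta .
\]
For $t_0>t-\delta$ we use $B^2\le\delta^{-1}$ instead. This proves (1).

(2) Let $\mathcal T=\partial_t+\nabla k\cdot\nabla$. The conjugate heat equation on $\tM/F$ gives $\frac d{dt}\int\kappa\,d\nu_t=\int\mathcal T\kappa\,d\nu_t$. With $w$ as above, we have $\Box\Delta w=2\langle\Ric,\nabla^2w\rangle$ and $\Box k=R-2\Delta k-|\nabla k|^2$. The contracted Bianchi identity gives $\nabla\Box k=2e^{-k}\dv(e^kS)$. Hence
\[
\Box(\mathcal Tw)=2\langle S,\nabla^2w\rangle+\langle\nabla\Box k,\nabla w\rangle=2e^{-k}\dv\big(e^kS(\nabla w)\big),
\]
which has the same form as \eqref{commY}. The derivative of $(z,t_0)\mapsto P_{t_0-\delta,t_0}\phi(z)$ along $\mathcal T$ is
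\[
\mathcal Tw(z,t_0)-\int\Delta\phi\,d\mu=\Big(\mathcal Tw(z,t_0)-\int\mathcal Tw(\cdot,s_0)\,d\mu\Big)+\int\nabla k\cdot\nabla\phi\,d\mu .
\]
The last term is removed by \eqref{inv}. As before we obtain $|\mathcal Ta|\le C\alpha(1+\beta)$, with $S$ replacing $\nabla Y$ in the definition of $\alpha$. By \eqref{int} with $\tau=\sigma$, the norms $\|\alpha\|_{L^2}$ and $\|\beta\|_{L^4}$ for the measure $d\nu_t\,dt$ on $\tM\times J$ are at most $C$. So $\|\mathcal T\kappa\|_{L^{4/3}}\le CL$, and (2) follows from H\"older's inequality.
\end{proof}

We shall use two kinds of intrinsic functions. The first is the diameter of the orbit,
\[
b(z,t;\delta)=\max_{h\in F}\dd_{t,\delta}(z,hz).
\]
The second is attached to an irreducible unitary representation $\rho$ of $F$, of dimension $d_\rho$:
\[
a_\rho(z,t;\delta)=\sup\Big\{\Big|\int\phi\,d\nu_{z,t|t-\delta}\Big|\ :\ \phi:\tM\to\mathbb C^{d_\rho},\ |\phi|\le1,\ \phi\circ h=\rho(h)\phi\ \text{ for }h\in F\Big\}.
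\]
Here $\phi$ is measurable. Representations are counted up to equivalence.

\begin{Lemma}\label{rep}
There are $a_0>0$ and $N<\infty$, depending only on $n$, such that the following hold whenever $t\in J$, $\delta\le\frac18$ and $b(z,t;\delta)\le\frac56$.
\begin{enumerate}[(1)]
\item If $b(z,t;\delta)\ge\frac13$, then $a_\rho(z,t;\delta)\ge a_0$ for some nontrivial $\rho$.
\item The sum of $d_\rho$ over all $\rho$ with $a_\rho(z,t;\delta)\ge a_0/2$ is at most $N$.
\end{enumerate}
\end{Lemma}
\begin{proof}
For $\theta>0$ let $A=\{h\in F:\dd_{t,\delta}(z,hz)\le\theta\}$, and let $\rho(A)$ be the average of $\rho$ over $A$. By Lemmas \ref{merge} and \ref{pack}, $F$ is covered by $C(n,\theta)$ left translates of $A$. Plancherel's formula, with Hilbert--Schmidt norms, gives
\begin{equation}\label{planch}
\sum_\rho d_\rho|\rho(A)|^2=|F|/|A|\le C(n,\theta).
\end{equation}

(1) Take $\theta=\frac1{32}$. Choose a real function $\phi$ with $|\phi|\le1$ such that $u(h)=\int\phi\,d\nu_{hz,t|t-\delta}$ has oscillation at least $\frac23$ on $F$. Let $\hat u(\rho)=|F|^{-1}\sum_hu(h)\rho(h)^{-1}$. For a unit vector $\xi$, the function $|F|^{-1}\sum_h(\phi\circ h)\rho(h)^{-1}\xi$ is admissible in the definition of $a_\rho$. Hence $\hat u(\rho)$ has operator norm at most $a_\rho$. The function
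\[
\bar u(h)=|A|^{-2}\sum_{h',h''\in A}u(hh'h'')=\sum_\rho d_\rho\tr\big(\hat u(\rho)\rho(h)\rho(A)^2\big)
\]
is within $\frac18$ of $u$, so its oscillation is at least $\frac14$. By \eqref{planch}, this oscillation is at most $C\max_{\rho\ne1}a_\rho$.

(2) Take $\theta=a_0/16$. If $a_\rho\ge a_0/2$, choose an admissible $\phi$ such that $\xi=\int\phi\,d\nu_{z,t|t-\delta}$ has $|\xi|\ge a_0/4$. For $h\in A$ we have $|\rho(h)\xi-\xi|\le2\theta\le|\xi|/2$. So $|\rho(A)|\ge\frac12$, and \eqref{planch} applies.
\end{proof}

Call $F$ \emph{$\eta$-small} if $b(x,0;\tau)\le\eta/\sqrt\tau$ for all $\tau\in(0,1]$. This property passes to subgroups. The next proposition produces a representation of bounded dimension which is invariant under conjugation, together with a bounded quantity which increases when we pass to its kernel.

\begin{Proposition}\label{descent}
There is $\eta=\eta(n)>0$, and for every nontrivial $\eta$-small finite group $F$ there is a number $E(F)\in[0,C]$, with the following property. Let $G$ be a group of deck transformations which normalizes $F$ and is generated by elements $\gamma$ with $\dd_{0,\sigma}(x,\gamma x)\le\eta$. Then $F$ has a unitary representation $\Pi$ of dimension at most $C$, whose equivalence class is invariant under $G$, such that $F'=\ker\Pi$ is trivial or satisfies $E(F')\ge E(F)+c$.
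\end{Proposition}
\begin{proof}
We assume $\eta\le\frac1{60}$ and decrease it in Steps 4 and 5. No other constant depends on $\eta$.

\emph{Step 1: the choice of scale and time.} Let $\chi$ be $0$ on $[0,\frac13]$, $1$ on $[\frac23,1]$, and linear in between. The function
\[
m(t,\delta)=\int\chi(b(\cdot,t;\delta))\,d\nu_t
\]
is continuous and nonincreasing in $\delta$. It tends to $1$ as $\delta\to0$, because $F$ acts freely. Put $t_*=-2\sigma$ and $s_*=t_*-\frac18$. By the triangle inequality and smallness,
\[
b(z,t_*;\tfrac18)\le\|\nu_{z,t_*|s_*}-\nu_{s_*}\|+\sqrt8\,\eta .
\]
By \eqref{TV} and \eqref{var}, the $\nu_{t_*}$-integral of the right side is at most $4\sqrt{H_n\sigma}+\frac1{20}=\frac3{20}$. Since $\chi(b)\le\frac32b$, we get $m(t_*,\frac18)<\frac12$. Let $\delta=\delta_F<\frac18$ be the largest number with $m(t_*,\delta)=\frac12$. As $b$ does not increase when we pass to a subgroup,
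\begin{equation}\label{scales}
\delta_{F'}\le\delta_F\quad\text{for every nontrivial subgroup }F'\subset F .
\end{equation}

Let $Y_i,B_i$ be given by Lemma \ref{transport}(1) for an orthonormal basis at $(y,t)$, chosen measurably, and set
\[
\mathcal D(y,t;t_0)=\sum_i\int B_i^2\,d\nu_{y,t|t_0}.
\]
Its integral in $t_0$ is at most $C$ for every $(y,t)$. By Lemma \ref{transport}(2), $m(t_0,\delta)\in[\frac14,\frac34]$ when $|t_0-t_*|\le c$. So Fubini's theorem provides a time $t_0\in J$ with
\begin{equation}\label{good}
\tfrac14\le m(t_0,\delta)\le\tfrac34,\qquad\int_{t_0}^0\!\int\mathcal D(y,t;t_0)\,d\nu_t(y)\,dt\le C .
\end{equation}
In Steps 2--4, the functions $b$ and $a_\rho$ are evaluated at time $t_0$ and scale $\delta$.

\emph{Step 2: the set $\Omega=\{\frac13\le b\le\frac23\}$ satisfies $\nu_{t_0}(\Omega)\ge c$.} Let $w=P_{t_0,t}\chi(b)$ and $q=P_{t_0,t}1_\Omega$. By \eqref{Y1} and the Cauchy--Schwarz inequality, $|\nabla w|^2\le9q\mathcal D$. For $\lambda\ge1$, the function $\Psi=(w(1-w)-\lambda q)_+$ vanishes at time $t_0$. Where $\Psi>0$ we have $q<1/(4\lambda)$. Hence, in the sense of distributions,
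\[
\Box\Psi\le2|\nabla w|^2\,1_{\{\Psi>0\}}\le\frac9{2\lambda}\mathcal D .
\]
Integrating against $\nu_t$ and using \eqref{good}, we get $\frac3{16}-\lambda\nu_{t_0}(\Omega)\le\Psi(x,0)\le C/\lambda$. The claim follows by taking $\lambda=\lambda(n)$ large.

\emph{Step 3: one representation occurs on a set of definite measure.} Let $\psi_1$ be $1$ on $[0,\frac23]$ and $0$ on $[\frac56,1]$. Let $\psi_2$ be $0$ on $[0,a_0/2]$ and $1$ on $[a_0,1]$. Both are linear in between. For nontrivial $\rho$ put
\[
\zeta_\rho=\psi_1(b)\psi_2(a_\rho),\qquad w_\rho=P_{t_0,t}\zeta_\rho^2,\qquad m_\rho=w_\rho(x,0)=\int\zeta_\rho^2\,d\nu_{t_0}.
\]
By Lemma \ref{rep}, at most $N$ of the $\zeta_\rho$ are nonzero at any point, and at each point of $\Omega$ one of them equals $1$. Thus
\begin{equation}\label{mass}
c\le\sum_\rho m_\rho\le N .
\end{equation}
Almost everywhere we have $|Y_i\zeta_\rho|\le CB_i1_{\{\zeta_\rho>0\}}$. Omitting those $w_\rho$ which vanish identically, we obtain from \eqref{Y1} and the Cauchy--Schwarz inequality
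\[
\Box\sum_\rho(-w_\rho\log w_\rho)=\sum_\rho\frac{|\nabla w_\rho|^2}{w_\rho}\le4\sum_{\rho,i}\int|Y_i\zeta_\rho|^2d\nu_{y,t|t_0}\le C\mathcal D .
\]
At time $t_0$ we have $\sum(-w_\rho\log w_\rho)\le N$. So \eqref{good} gives $\sum m_\rho\log(1/m_\rho)\le C$. Together with \eqref{mass}, this shows that
\[
\max_\rho m_\rho\ge c_1=c_1(n)>0 .
\]

\emph{Step 4: invariance under $G$.} For $\gamma\in G$ let $\rho^\gamma(h)=\rho(\gamma h\gamma^{-1})$. The definitions give $b\circ\gamma=b$ and $a_\rho\circ\gamma=a_{\rho^\gamma}$. Hence $m_{\rho^\gamma}=\int\zeta_\rho^2\,d\nu_{\gamma x,0|t_0}$, and for each generator $\gamma$,
\[
|m_{\rho^\gamma}-m_\rho|\le\dd_{0,|t_0|}(x,\gamma x)\le\eta .
\]
By \eqref{mass}, at most $2N/c_1$ of the $m_\rho$ exceed $c_1/2$. So $[c_1/2,c_1]$ contains an open interval of length $c_2(n)$ in which there is no $m_\rho$. Let $\mathcal X$ be the set of $\rho$ for which $m_\rho$ lies above this interval. It is nonempty, and it is $G$-invariant if $\eta<c_2$. Each of its members has $d_\rho\le N$. We take $\Pi=\bigoplus_{\rho\in\mathcal X}\rho$.

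\emph{Step 5: the gain of Fisher information.} Let $F'=\ker\Pi$ and $Q=F/F'$, and fix $\rho\in\mathcal X$. Let $\mathsf I_F$ and $\mathsf I_{F'}$ be the Fisher traces of $\tM/F$ and $\tM/F'$. If $K'$ is the heat kernel of $\tM/F'$, put
\[
K_1=\sum_{h\in Q}K'(z,t\,|\,hy,s),\qquad p_h=\frac{K'(z,t\,|\,hy,s)}{K_1},\qquad\Theta=\sum_{h\in Q}p_h\,\rho(h),
\]
and define
\[
V(z,t;s)=\frac1{|Q|}\int_{\tM/F'}|\Theta|^2K_1\,dg_s(y).
\]
We claim that
\begin{equation}\label{V}
a_\rho^2(z,t;t-s)\le V\le2Nb(z,t;t-s),\qquad\partial_sV\ge0,\qquad\Box_{z,t}V\ge-2N(\mathsf I_{F'}-\mathsf I_F).
\end{equation}
For an admissible $\phi$ we have $P_{s,t}\phi(z)=|Q|^{-1}\int\Theta\phi\,K_1\,dg_s$, which gives the lower bound. Since $\sum_h\rho(h)=0$, we have $|\Theta|\le\sqrt{d_\rho}\,\min\{1,\sum_h|p_h-|Q|^{-1}|\}$. The integral of the last sum against $|Q|^{-1}K_1\,dg_s$ is the $L^1$ distance from $K'$ to its $Q$-average, which is at most $2b$. This gives the upper bound.

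Both $K_1$ and $K_1\Theta$ solve the heat equation in $(z,t)$ and the conjugate heat equation in $(y,s)$. Hence
\[
\partial_sV=\frac2{|Q|}\int|\nabla_y\Theta|^2K_1\,dg_s,\qquad\Box_{z,t}V=-\frac2{|Q|}\int|\nabla_z\Theta|^2K_1\,dg_s .
\]
The proof of \eqref{V} is completed by noting that
\[
|\nabla_z\Theta|^2\le d_\rho\sum_h\frac{|\nabla_zp_h|^2}{p_h},\qquad
\frac1{|Q|}\int\sum_h\frac{|\nabla_zp_h|^2}{p_h}\,K_1\,dg_s=\mathsf I_{F'}-\mathsf I_F .
\]

Now let the time in $\zeta_\rho$ vary, and set $V=0$ for $s<-1$. If $\zeta_\rho(z,t)>0$, then \eqref{V} and Lemma \ref{merge} give
\[
V(z,t;t-\delta)\ge a_0^2/4,\qquad V(z,t;t-\Lambda\delta)\le2NC_0\Lambda^{-1/2}\le a_0^2/8
\]
for a suitable $\Lambda=\Lambda(n)>1$. Let $v(t,s)=\int V(\cdot,t;s)\,d\nu_t$. By Lemma \ref{transport}(2), $\int\zeta_\rho^2\,d\nu_t\ge c_1/4$ on a time interval of length $c$. Since $\partial_sV\ge0$, it follows that
\begin{equation}\label{drop}
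\int_{-1+\delta}^0\big(v(t,t-\delta)-v(t,t-\Lambda\delta)\big)\,dt\ge c_3=c_3(n)>0 .
\end{equation}
Define
\[
\mathcal I_F(\tau)=\tau\int_{-1+\tau}^0\int\mathsf I_F(z,t;t-\tau)\,d\nu_t(z)\,dt,\qquad
E(F)=\int_{\delta_F}^{\Lambda\delta_F}\mathcal I_F(\tau)\,\frac{d\tau}\tau,
\]
with $\mathcal I_F(\tau)=0$ for $\tau>1$. By \eqref{fisher}, $\mathcal I_F$ is nonincreasing and $0\le E(F)\le\frac n2\log\Lambda$. Using $\partial_tv=\int\Box V\,d\nu_t$, then \eqref{drop}, and then the smallness of $F$, we find
\begin{align*}
2N\int_\delta^{\Lambda\delta}(\mathcal I_{F'}-\mathcal I_F)\,\frac{d\tau}\tau
&\ge\int_{-1}^{-\delta}\Big(v(s+\delta,s)-v\big(\min\{s+\Lambda\delta,0\},s\big)\Big)\,ds\\
&\ge c_3-\int_{-1}^0V(x,0;s)\,ds\ \ge\ c_3-4N\eta .
\end{align*}
Take $\eta\le c_3/(8N)$. If $F'$ is nontrivial, then \eqref{scales} and the monotonicity of $\mathcal I_{F'}$ give
\[
E(F')\ge\int_\delta^{\Lambda\delta}\mathcal I_{F'}\,\frac{d\tau}\tau\ge E(F)+\frac{c_3}{4N}.\qedhere
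\]
\end{proof}

The last ingredient is the structure theorem for approximate groups.

\begin{Theorem}[{\cite[Theorem 1.6]{BGT12}}]\label{BGT}
Let $A$ be a finite symmetric subset of a group $\Gamma$ with $1\in A$, and suppose that $A^2$ is covered by $L$ left translates of $A$. Then there are a subgroup $G\subset\Gamma$ and a finite normal subgroup $F$ of $G$ such that $A$ is covered by $C(L)$ left cosets of $G$, $F\subset A^4$, and $G/F$ is nilpotent with step and number of generators at most $C(L)$.
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
We prove the conclusion for every group $\Gamma$ of deck transformations with a symmetric generating set $\Sigma\ni1$ satisfying
\begin{equation}\label{short}
\dd_{0,\varepsilon_0^2}(x,\gamma x)\le\tfrac12\quad\text{for all }\gamma\in\Sigma,
\end{equation}
where $\varepsilon_0=\varepsilon_0(n)$ is chosen below. Loops of length at most $\varepsilon_0$ satisfy \eqref{short}, so we may then take $\varepsilon(n)=\varepsilon_0/\sqrt2$. By Lemma \ref{merge},
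\begin{equation}\label{words}
\dd_{0,\tau}(x,\gamma x)\le jC_0\varepsilon_0/\sqrt\tau\quad\text{for all }\gamma\in\Sigma^j .
\end{equation}

Let $\eta$ be as in Proposition \ref{descent}, put $\delta_1=(\eta/C_0)^2$, and consider
\[
A=\{\gamma\in\Gamma:\dd_{0,\delta_1}(x,\gamma x)\le\tfrac15\}.
\]
This set is symmetric. It is finite, because by Lemma \ref{merge} its elements move a center of $\nu_{-\delta_1}$ by a bounded distance. By Lemmas \ref{merge} and \ref{pack}, $A^2$ is covered by $C$ left translates of $A$. Let $F\lhd G$ be given by Theorem \ref{BGT}, with $A$ covered by $j=j(n)$ cosets of $G$. Every $h\in F\subset A^4$ satisfies $\dd_{0,\delta_1}(x,hx)\le\frac45$, so $F$ is $\eta$-small by Lemma \ref{merge}.

For small $\varepsilon_0$, \eqref{words} gives $\Sigma^j\subset A$. The number of left cosets of $G$ which meet $\Sigma^i$ increases strictly with $i$ until every coset is met. Hence $[\Gamma:G]\le j$, and by Schreier's lemma $G$ is generated by elements of $\Sigma^{2j+1}$. After decreasing $\varepsilon_0$, these satisfy $\dd_{0,\sigma}(x,\gamma x)\le\eta$.

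We now apply Proposition \ref{descent} repeatedly. Each kernel is again normal in $G$ and $\eta$-small. Since $E$ is bounded, we obtain a chain
\[
F=F_0\supset F_1\supset\dots\supset F_l=\{1\},\qquad l\le C,
\]
in which $Q_i=F_i/F_{i+1}$ has a faithful representation $\Pi_i$ of dimension at most $C$ with $G$-invariant equivalence class.

By Jordan's theorem, $Q_i$ has an abelian subgroup of index at most $C$. By the Chermak--Delgado theorem \cite[Theorem 1.41]{Is08}, it has a characteristic abelian subgroup $Z_i$ of index at most $C^2$. The group $G$ permutes the boundedly many characters occurring in $\Pi_i|_{Z_i}$, and these separate the points of $Z_i$. It also acts on the group $Q_i/Z_i$ of bounded order. Therefore the subgroup $G^*\subset G$ acting trivially on every $Z_i$ and every $Q_i/Z_i$ has bounded index.

If $G/F$ has step $s$, then the $(s+1)$-st term of the lower central series of $G^*$ lies in $F$. Each two further commutators with $G^*$ carry $F_i$ into $F_{i+1}$. So $G^*$ is nilpotent of step at most $s+2l$.

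Finally, $Z_i$ is a finite subgroup of a torus of bounded dimension, so it has boundedly many generators. The same is true of $Q_i/Z_i$ and $G/F$, hence of $G$, and hence of $\Gamma$.
\end{proof}

\section{Applications to Ancient and Long-Time Solutions}

On an ancient solution any finite set of loops is short at a sufficiently large scale. Because the index in Theorem \ref{main} is uniform, we can also treat groups which are not finitely generated, as was done for nonnegative Ricci curvature in \cite{KW11}.

\begin{proof}[Proof of Theorem \ref{ancient}]
Taking $r$ large in Theorem \ref{main} proves both assertions for finitely generated subgroups. Write $\pi_1(M)$ as an increasing union of finitely generated subgroups $\Gamma_i$. Let $\mathcal S_i$ be the set of nilpotent subgroups of $\Gamma_i$ whose index and step are at most $C(n)$. This set is nonempty. It is finite, since a finitely generated group has finitely many subgroups of each finite index.

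Intersection with $\Gamma_i$ maps $\mathcal S_{i+1}$ into $\mathcal S_i$. By K\"onig's lemma there are $G_i\in\mathcal S_i$ with $G_{i+1}\cap\Gamma_i=G_i$ for all $i$. Their union is nilpotent, with index and step at most $C(n)$.
\end{proof}

We conclude with the statements about closed flows starting at time $0$.

\begin{proof}[Proof of Corollary \ref{longtime}]
The group $\pi_1(M,p)$ is generated by loops of length at most $3\diam(g_t)$. So (1) follows from Theorem \ref{main} with $r=\sqrt t$.

For (2), shift and rescale $[0,t]$ to $[-2,0]$, and let $\Gamma$ be generated by all deck transformations satisfying \eqref{short}. We have shown that $\Gamma$ has at most $C(n)$ generators. The generators $\gamma$ of $\pi_1(M)$ just mentioned move $x$ by at most $3\sqrt2D$, so the measures $\nu_{\gamma x,0|-\varepsilon_0^2}$ have mutual $W_1$-distances at most $6\sqrt2D$. If $\gamma$ and $\gamma'$ lie in different left cosets of $\Gamma$, then $\dd_{0,\varepsilon_0^2}(\gamma x,\gamma'x)>\frac12$. By Lemma \ref{pack}, these generators lie in at most $C(n,D)$ cosets, which proves (2).

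For (3), we use the standard properties of the fundamental group of a closed negatively curved manifold. Its virtually nilpotent subgroups are cyclic, each nontrivial element lies in a unique maximal cyclic subgroup, and no nontrivial cyclic subgroup is normal. Suppose that (3) fails. Then, for every $z\in\tM$, the elements with $\dist_t(z,\gamma z)<\varepsilon(n)\sqrt t$ generate a nontrivial group. By Theorem \ref{main} this group is cyclic, so it lies in a unique maximal cyclic subgroup $Z(z)$. The map $z\mapsto Z(z)$ is locally constant, hence constant. Since $Z(\gamma z)=\gamma Z(z)\gamma^{-1}$, the subgroup $Z(z)$ is normal, which is a contradiction.
\end{proof}

\end{document}
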